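\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title{Scattering for the defocusing nonlinear wave equation in two dimensions without symmetry or weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We prove scattering for the defocusing wave equation on $\R^2$ with any odd power $p \geq 7$, for all data in $(\dot H^{1/2} \cap \dot H^1) \times (\dot H^{-1/2} \cap L^2)$. Earlier large data results for this equation, such as \cite{GV} and \cite{WY}, require a finite weighted energy. The proof applies the I-method to the conformal energy. Its main new ingredient is a spacetime bound that depends only on the energy, which we deduce from an almost Morawetz estimate.

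\section{Introduction}
This paper concerns the long time behavior of real valued solutions of the defocusing wave equation in the plane,
\begin{equation}\label{1.1}
u_{tt} - \Delta u + u^p = 0, \qquad (u,u_t)(0) = (u_0,u_1),
\end{equation}
where $p \geq 7$ is odd. Write $\dot\HH^s = \dot H^s(\R^2) \times \dot H^{s-1}(\R^2)$. The critical exponent is $s_c = 1 - \frac{2}{p-1} \in (\frac12,1)$. In dimensions $d \geq 2$, these are the only odd powers strictly between the conformal and the energy critical power. The energy
\begin{equation}\label{1.2}
E = \int \frac12 u_t^2 + \frac12 |\nabla u|^2 + \frac{u^{p+1}}{p+1}\, dx
\end{equation}
is conserved, so finite energy solutions are global. In contrast to the Schr\"odinger and Klein--Gordon equations, no unweighted conserved quantity controls low frequencies. This is the obstacle to scattering.

The classical substitute is the conformal energy, which requires $|x| \nabla u_0, |x| u_1 \in L^2$, see \cite{St}, \cite{GP}, \cite{GV}. More recent decay and scattering results in the plane \cite{WY} also use weighted energies. Without weights, scattering is known in three dimensions for radial data \cite{D3}, and \cite{DLMM} treats nonradial solutions under an a priori assumption on the critical norm. We remove the weights for $(\ref{1.1})$.

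\begin{theorem}\label{t1.1}
Let $p \geq 7$ be odd and $(u_0,u_1) \in \HH := \dot\HH^{1/2} \cap \dot\HH^1$. The global solution of $(\ref{1.1})$ lies in $L^r_{t,x}(\R \times \R^2)$ for all $6 \leq r < \infty$, and there are free waves $u^\pm$ such that
\begin{equation}\label{1.3}
\lim_{t \to \pm\infty} \| (u - u^\pm, u_t - u^\pm_t)(t) \|_{\HH} = 0.
\end{equation}
\end{theorem}

\noindent In particular $u$ scatters in the energy space and in $\dot\HH^{s_c}$. To the best of my knowledge, this is the first scattering theorem for an energy subcritical, pure power wave equation on Euclidean space that covers all data in an unweighted $L^2$-based Sobolev space, with no symmetry and no a priori bound. It does not cover data lying only in $\dot\HH^{s_c}$, and the $L^6_{t,x}$ bound we obtain depends on the profile of the data. The proof relies on the following estimate, which is uniform.

\begin{theorem}\label{t1.2}
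For $u$ as in Theorem $\ref{t1.1}$ and $(p+1)(4p+21) \leq q < \infty$,
\begin{equation}\label{1.4}
\| u \|_{L^q_{t,x}(\R \times \R^2)} \leq C(p,q,E).
\end{equation}
\end{theorem}

Our scheme is the one Dodson \cite{D1} used for the quintic Schr\"odinger equation on the line. It combines the I-method of \cite{CKSTT}, an almost Morawetz estimate, and a linear-nonlinear decomposition (see also \cite{R}) in which the nonlinear part is small at high frequencies. As in \cite{D2}, we iterate this gain in the frequency. Su and Zhao \cite{SZ} recently removed the radial assumption from the three dimensional result of \cite{D2} by using the energy of the low frequencies. The flux through light cones plays that role here.

The I-method ordinarily compensates for a lack of regularity. We use it to compensate for a lack of decay. The Penrose transform (see \cite{Ch}, \cite{BSZ}) turns $\dot\HH^{1/2}$ data into $H^{1/2}$ data on the sphere, where the conformal energy is an $H^1$ quantity. The Morawetz weight is a variant of Nakanishi's \cite{Na}. Theorem $\ref{t1.2}$ was suggested by Serre's estimates for positive divergence free tensors \cite{Se}, although the stress tensor of $(\ref{1.1})$ is not positive and his results are not used.\vspace{5mm}

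\noindent The linear estimates, the I-operator and the linear-nonlinear decomposition are in $\S 2$. The increment of the modified conformal energy is estimated in $\S 3$. Theorem $\ref{t1.2}$ is proved in $\S 4$, which uses nothing from $\S 2$ and $\S 3$ except the existence of $u$. The proof of Theorem $\ref{t1.1}$ is completed in $\S 5$.

\section{Local Well-posedness}
By Sobolev embedding, $u \mapsto u^p$ is locally Lipschitz from $\dot H^{1/2} \cap \dot H^1$ to $L^{4/3} \cap L^2 \subset \dot H^{-1/2} \cap L^2$. So $(\ref{1.1})$ is locally well-posed in $\HH$. The Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\| f \|_{L^r}^r \lesssim \| f \|_{L^{p+1}}^{p+1} \| \nabla f \|_{L^2}^{r-p-1}, \qquad p+1 \leq r < \infty,
\end{equation}
gives $\| u(t)^p \|_{L^{4/3} \cap L^2} \leq C(E)$. Hence the solution is global, and $(u,u_t) \in C(\R;\HH)$.

Fix the exponents
$$k = \frac{p-5}{2} \geq 1, \qquad q = (p+1)(4p+21), \qquad A = \frac1k \Big( \frac{5q}{6} - p \Big) \geq p,$$
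and a power of two $D \geq 8(p+1)$. There will be three large parameters, chosen in the order $K$, $\nu$, $R$. The last two are powers of two, and $R$ may depend on the profile of the data. Set $N = \nu R$. Constants in $\lesssim$ depend only on $p$ and $\| (u_0,u_1) \|_{\HH}$. Constants $C_K$ may also depend on $K$. The symbol $\lessapprox$ hides a factor $C_K (\log N)^C$.\vspace{5mm}

\noindent \textbf{The Penrose transform.} Send $(t,x)$ to $(T,y) \in \R \times S^2$, where $y$ has longitude $x/|x|$ and polar angle $\alpha$, and
$$T \pm \alpha = 2 \arctan \frac{t \pm |x|}{R}.$$
Let $\Lambda = (\frac14 - \Delta_{S^2})^{1/2}$, which equals $l + \frac12$ on spherical harmonics of degree $l$. Put
\begin{equation}\label{Om}
\rho = \pi - T - \alpha, \qquad \Omega = \cos T + \cos\alpha = 2 \sin(\rho/2) \sin(T + \rho/2).
\end{equation}
The half space $t \geq 0$ is mapped onto $\{ T \geq 0, \rho > 0 \}$. Under the substitution $u = (\Omega/R)^{1/2} \phi$, equation $(\ref{1.1})$ becomes $(\partial_T^2 + \Lambda^2)\phi + (\Omega/R)^k \phi^p = 0$. Stereographic projection intertwines $|\nabla|$ and $\Lambda$ (see \cite{Be}), so the transformed data satisfy
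$$\| (\phi_0,\phi_1) \|_{H^{1/2} \times H^{-1/2}} \sim \| (u_0,u_1) \|_{\dot\HH^{1/2}}.$$

Let $0 < \eta < 1/N$ and $\D = \{ T \geq 0, \rho > \eta \}$. This is the image of the bounded cone $\{ t \geq 0,\ t + |x| < R \cot(\eta/2) \}$. Cut off the transformed nonlinearity to $\D$, where it lies in $L^{6/5}$, and solve the linear equation on $[0,\pi] \times S^2$ with this forcing and data $(\phi_0,\phi_1)$. By finite speed of propagation the solution extends $\phi|_{\D}$, and we still call it $\phi$. Thus
\begin{equation}\label{eq}
(\partial_T^2 + \Lambda^2)\phi + g\phi^p = 0, \qquad g = (\Omega/R)^k 1_{\D}.
\end{equation}
The function $g$ is nonincreasing in $T$. We write $g_T$ for its derivative inside $\D$, extended by zero. Regarding $u$ as a function on $\D$, we have there
\begin{equation}\label{conf}
g \phi^{2k} = u^{2k}, \qquad \phi^6 \, dT dy = u^6 \, dt dx.
\end{equation}
All estimates will be uniform in $\eta$. Spacetime norms on the cylinder are taken over $J \times S^2$, where $J = [0,T_1] \subset [0,\pi]$.\vspace{5mm}

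\noindent \textbf{Littlewood--Paley operators.} Let $\varphi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $P_{\leq M} = \varphi(\Lambda/M)$, $P_{>M} = 1 - P_{\leq M}$, and $f_{>M} = P_{>M} f$. The function $P_{\leq M} f$ has degree at most $2M$, and degrees add under multiplication. With $d$ the distance on $S^2$, define
$$\A_M f(y) = \int M^2 (1 + M d(y,y'))^{-10(A+2)} |f(y')| \, dy'.$$
We use the following standard consequences of the parametrix for $e^{iT\Lambda}$, see \cite{So}, \cite{Ka}. For $M \geq 1$ and $\beta \in C_c^\infty((0,\infty))$,
\begin{equation}\label{ker1}
|P_{\leq M} f| + M^{-1} |\nabla P_{\leq M} f| + |\beta(\Lambda/M) f| \lesssim \A_M f.
\end{equation}
For $|T|$ less than a small constant $c_0$, the kernel of $e^{iT\Lambda} \beta(\Lambda/M)$ is
\begin{equation}\label{ker2}
O\Big( M^2 (1 + M|T|)^{-1/2} \big( 1 + M \big| |T| - d(y,y') \big| \big)^{-2} \Big).
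\end{equation}
Finally, we have the Strichartz estimate
\begin{equation}\label{str}
\| e^{iT\Lambda} f \|_{L^6} \lesssim \| f \|_{H^{1/2}}.
\end{equation}

\noindent \textbf{Weighted spaces.} For $F \geq 0$, let $\Phi(F)$ be the least constant such that
$$\iint \gamma(T \pm d(y,y_0)) F \, dT dy \leq \Phi(F) \| \gamma \|_{L^1(\R)}$$
for all $\gamma \geq 0$, all $y_0$ and both signs. This measures the integrals of $F$ over light cones. Its analogue for cones of thickness $1/N$ is
$$\Phi_N(F) = \sup_{T_0,y_0,\pm} N \iint_{|T \pm d(y,y_0) - T_0| \leq 1/N} F.$$
A circle meets a disc of radius $r$ in length $O(r)$. So $\A_N$ maps $\gamma(T \pm d(\cdot,y_0))$ to a function bounded by $C(\gamma * \kappa)(T \pm d(\cdot,y_0))$, where $\kappa(s) = N(1 + N|s|)^{-2}$. Hence
\begin{equation}\label{thin}
\Phi(\A_N F) \lesssim \Phi_N(F).
\end{equation}
Define the norms
$$\| V \|_{\V_M} = \inf \Big\{ \big( M^{-1} \Phi(V_1^{3/2}) \big)^{2/3} + \| V_2 \|_{L^{3/2}} : |V| \leq V_1 + V_2, \ V_i \geq 0 \Big\},$$
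$$\| f \|_{X_M}^2 = \sup_{\| V \|_{\V_M} \leq 1} \iint |V| |f|^2,$$
$$\| f \|_{Y_M} = \| f \|_{X_M} + \| \Lambda^{-1} f_T \|_{X_M} + \| (f,f_T) \|_{L^\infty (H^{1/2} \times H^{-1/2})}.$$
Then $\| f \|_{L^6} \leq \| f \|_{X_M}$ and
\begin{equation}\label{CS}
\iint |V f f'| \leq \| V \|_{\V_M} \| f \|_{X_M} \| f' \|_{X_M}.
\end{equation}
Replacing $M$ by $M/D$ gives equivalent norms. The norms of $\V_M$ and $X_M$ are monotone and rotation invariant. Moreover,
$$\A_{M'} f(y) \lesssim \int_{SO(3)} M'^3 (1 + M'|O - 1|)^{-10(A+2)-1} |f(Oy)| \, dO.$$
Therefore the operators $\A_{M'}$, and with them those in $(\ref{ker1})$, are uniformly bounded on $\V_M$ and $X_M$.

The next lemma serves as our bilinear estimate. Weighted $L^2$ estimates for the wave equation under other conditions on the weight appear in \cite{RV}. The summation over level sets follows \cite{KT}.

\begin{lemma}\label{l2.1}
Let $P = P_{>M}$ with $M \geq 1$, or let $M = 1$ and $P$ be the identity. Suppose $(\partial_T^2 + \Lambda^2) f = P(F_1 + F_2)$, $(f,f_T)(0) = P(f_0,f_1)$, and $|F_1| \leq V|h|$. Then
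$$\| f \|_{Y_M} \lesssim \| P(f_0,f_1) \|_{H^{1/2} \times H^{-1/2}} + \| V \|_{\V_M} \| h \|_{X_M} + \| F_2 \|_{L^{6/5}}.$$
\end{lemma}

\noindent \emph{Proof:} After subdividing, we may assume $|J| \leq c_0$. For dyadic $M_1 \geq M$ let
$$SF(T) = \int_{T' < T} e^{\pm i(T-T')\Lambda} \beta(\Lambda/M_1) F(T') \, dT',$$
or the same operator with $T' > T$. Write $S = \sum_\tau S_\tau$ over dyadic $\tau \geq 1/M_1$, where $|T - T'| \sim \tau$ in $S_\tau$, except that $|T - T'| \leq \tau$ in the first piece. Let $U$, $U'$ be sets with $\Phi(1_U) \leq s$ and $\Phi(1_{U'}) \leq s'$. Unitarity, and Schur's test with $(\ref{ker2})$, give respectively
\begin{equation}\label{two}
\| S_\tau \|_{L^2 \to L^2} \lesssim \tau, \qquad \| 1_U S_\tau 1_{U'} \|_{L^2 \to L^2} \lesssim (M_1 s s'/\tau)^{1/2}.
\end{equation}
For $U = U'$ the smaller of these bounds sums to $O(M_1^{1/3} s^{2/3})$. So by $TT^*$,
$$\| 1_U e^{\pm iT\Lambda} \beta(\Lambda/M_1) f_0 \|_{L^2} \lesssim M_1^{1/6} s^{1/3} \| f_0 \|_{L^2}.$$
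Minkowski's inequality on time intervals of length $\tau$ now gives $\| 1_U S_\tau \| \lesssim M_1^{1/6} s^{1/3} \tau^{1/2}$. Combine this with the second bound in $(\ref{two})$ and sum in $\tau$. Taking adjoints if $s > s'$, we get
$$\| 1_U S 1_{U'} \| \lesssim M_1^{1/3} (ss')^{1/3} \min(s/s', s'/s)^{1/12}.$$
Suppose $W, W' \geq 0$ and $\Phi(W^3), \Phi(W'^3) \leq M$. For the level set $\{ 2^j \leq W < 2^{j+1} \}$ we may take $s = 2^{-3j} M$. The level sets are disjoint, so Schur's test for the matrix $2^{-|j-j'|/4}$ yields
\begin{equation}\label{kato}
M_1^{-1} \| W S W' \|_{L^2 \to L^2} \lesssim (M/M_1)^{2/3}.
\end{equation}

Summing in $M_1$ bounds the Duhamel operator of $\Lambda^{-1} e^{\pm iT\Lambda} P$ between the weights $W$ and $W'$. By $TT^*$, $(\ref{kato})$ also gives $\| W e^{\pm iT\Lambda} P f_0 \|_{L^2} \lesssim \| P f_0 \|_{H^{1/2}}$. This estimate, $(\ref{str})$, and their duals give all the Duhamel estimates in which at least one side is $L^6$, $L^{6/5}$ or $L^\infty H^{1/2}$. Indeed, in these cases the time exponent strictly increases, so the Christ--Kiselev lemma \cite{CK} applies. To finish, split $V$, and the weights in the definition of $X_M$, as in the definition of $\V_M$. $\Box$\vspace{5mm}

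\noindent \textbf{The I-operator.} Let $I = P_{\leq N}$, $\psi = I\phi$ and $w = \phi - \psi$. The modified conformal energy is
$$\E(T) = \int_{S^2} \frac12 \Big( \psi_T^2 + |\nabla\psi|^2 + \frac14 \psi^2 \Big) + \frac{g\psi^{p+1}}{p+1} \, dy.$$
For dyadic $1 \leq M \leq N$ we always write $m = M/R$, so that $m \leq \nu$.

\begin{lemma}\label{l2.2}
If $R$ is large, then $\E(0) \lesssim R$ and $\| P_{>M}(\phi_0,\phi_1) \|_{H^{1/2} \times H^{-1/2}} \lesssim m^{-1/2}$ for $1 \leq M \leq N$.
\end{lemma}

\noindent \emph{Proof:} Split $(u_0,u_1)$ into a $C_c^\infty$ pair and a remainder of $\HH$ norm at most $\nu^{-1/2}$. Call their transforms $(\phi_0',\phi_1')$ and $(\phi_0'',\phi_1'')$. As $R \to \infty$ the first pair concentrates at the north pole, where $\Omega = 2$. So by scaling, for large $R$,
$$\| (\phi_0',\phi_1') \|_{H^1 \times L^2}^2 + R^{-k} \| \phi_0' \|_{L^{p+1}}^{p+1} \lesssim R.$$
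The second pair is $O(\nu^{-1/2})$ in $H^{1/2} \times H^{-1/2}$. Hence $\| I(\phi_0'',\phi_1'') \|_{H^1 \times L^2}^2 \lesssim N/\nu = R$, and by Sobolev embedding
$$R^{-k} \| I\phi_0'' \|_{L^{p+1}}^{p+1} \lesssim R^{-k} N^{k+1} \nu^{-k-3} \leq R.$$
Both claims follow. $\Box$\vspace{5mm}

Put $\zeta = \big| |\psi_T| - |\nabla\psi| \big|$ and
$$\mathcal Z(T_1) = \frac1R \Big( \sup_J \E + \iint |g_T| \psi^{p+1} + \Phi_N(\zeta^2 + g\psi^{p+1}) \Big) + \nu \| w \|_{L^6 \cap L^\infty L^2}^2.$$
Until the end of $\S 3$ we assume that
\begin{equation}\label{boot}
\mathcal Z(T_1) \leq K.
\end{equation}

The coefficient $g$ is not smooth at null infinity, $\rho = 0$, so we isolate a thin layer there. For $1 \leq M \leq N$ let
$$\omega = M^{-9/10}, \qquad \F_M = \D \cap \{ \rho \leq 10\omega \}.$$
Choose $0 \leq \chi_M \leq 1$ with $\chi_M = 1$ for $\rho \geq 10\omega$, $\chi_M = 0$ for $\rho \leq 4\omega$, and $|\nabla_y^j \chi_M| \lesssim_j \omega^{-j}$. Since $M\omega = M^{1/10}$,
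\begin{equation}\label{smooth}
\| P_{>M/8}(\chi_M g) \|_{L^\infty} \lesssim M^{-A}.
\end{equation}
Let $\A_M'$ be $\A_M$ with its kernel restricted to $d(y,y') \leq \omega$. By $(\ref{Om})$, $g(T,y') \sim g(T,y)$ if $\rho(T,y) \geq 4\omega$ and $d(y,y') \leq \omega$. So for $1 \leq r \leq p+1$, using Jensen's inequality,
\begin{equation}\label{avg}
\A_M f \leq \A_M' f + M^{-A} \| f(T) \|_{L^1}, \qquad \chi_M g (\A_M' f)^r \lesssim \A_M(g|f|^r).
\end{equation}
By $(\ref{boot})$, $\| \phi(T) \|_{L^1} + \| \psi(T) \|_{H^1} \lesssim (KR)^{1/2}$.

\begin{lemma}\label{l2.3}
For $1 \leq M \leq N$,
\begin{equation}\label{layer}
\aligned
\| g\psi^p \|_{L^{6/5}(\F_M)} &\lessapprox R^{5/6}\omega, \\
\| g\psi^{p-1} \|_{L^{3/2}(\F_M)} \lessapprox R^{2/3}\omega, \qquad & \| g\psi^{p-1} \|_{L^3(\F_M)} \lessapprox R^{4/3}\omega.
\endaligned
\end{equation}
Fix a constant $0 < c < 1$, define $\lambda$ by $\lambda^k = cm/K$, and set
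$$V^M = g\phi^{p-1} 1_{|u| \leq \lambda}, \qquad F^M = g|\phi|^p 1_{|u| > \lambda}.$$
If $R$ is large, then
\begin{equation}\label{pot}
\| V^M \|_{\V_M} \lesssim c^{2/3}, \qquad \| F^M \|_{L^{6/5}} \lesssim (cm/K)^{-A}.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} We have $\Omega \leq \rho(\sin T + \rho)$ and $|g_T| = kg \sin T/\Omega$. So $g \lesssim \omega |g_T|$ on the part of $\F_M$ where $\sin T \geq \omega$. The remaining times have measure $O(\omega)$. Hence $(\ref{boot})$ gives
$$\iint_{\F_M} g\psi^{p+1} \lesssim KR\omega.$$
Also $\| \psi(T) \|_{L^\infty}^2 \lesssim \E(T) \log N \lessapprox R$, so $g\psi^{2k} \lessapprox \omega$ on $\F_M$. The three integrands in $(\ref{layer})$ are $g\psi^{p+1}$ multiplied by $(g\psi^{2k})^{1/5}$, $(g\psi^{2k})^{1/2}$ and $(g\psi^{2k})^2 \psi^6$ respectively. This proves $(\ref{layer})$.

By $(\ref{conf})$ and Theorem $\ref{t1.2}$,
$$\| F^M \|_{L^{6/5}}^{6/5} \leq \iint_{|u| > \lambda} |u|^{6p/5} \, dt dx \lesssim \lambda^{6p/5 - q} = \lambda^{-6kA/5}.$$
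For $V^M$ we distinguish three regions.\vspace{3mm}

\noindent \textbf{Case 1, $|w| > |\psi|$:} Here $V^M \lesssim \lambda^{2k} w^4$, and $\| \lambda^{2k} w^4 \|_{L^{3/2}} \leq (cm/K)^2 (K/\nu)^2 \leq c^2$.\vspace{3mm}

\noindent \textbf{Case 2, $|w| \leq |\psi|$, inside $\F_N$:} Here $V^M \lesssim g\psi^{p-1}$. By $(\ref{layer})$ its $L^{3/2}$ norm tends to zero as $R \to \infty$.\vspace{3mm}

\noindent \textbf{Case 3, $|w| \leq |\psi|$, outside $\F_N$:} Here $(V^M)^{3/2} \leq \lambda^k g\phi^{p+1} \lesssim \lambda^k \chi_N g\psi^{p+1}$. Since $|\psi| \lesssim \A_N \psi$, $(\ref{avg})$ gives $\chi_N g\psi^{p+1} \lesssim \A_N(g\psi^{p+1}) + 1$. By $(\ref{thin})$ this region contributes $O((\lambda^k KR/M)^{2/3}) = O(c^{2/3})$. $\Box$\vspace{5mm}

We can now carry out the linear-nonlinear decomposition. In $(\ref{lts})$ below, $m^{-1/2}$ is the size of the linear evolution. The term that depends on $K$ decays much faster.

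\begin{theorem}\label{t2.4}
For $D \leq M \leq N$ we have $P_{>M}(g\phi^p) = P_{>M}(F_1 + F_2)$, where
\begin{equation}\label{dec}
\aligned
|F_1| \leq V(|\phi_{>M/D}| + |w|), \qquad \| V \|_{\V_M} \lesssim c^{2/3}, \\
\| F_2 \|_{L^{6/5}} \leq m^{-1/2} + C_K m^{-A},
\endaligned
\end{equation}
and $c$ is a small constant independent of $K$, $\nu$, $R$. Moreover, for $1 \leq M \leq N$,
\begin{equation}\label{lts}
\| \phi_{>M} \|_{Y_M} \lesssim m^{-1/2} + C_K m^{-A},
\end{equation}
and
\begin{equation}\label{L6}
\| \phi \|_{L^6} \leq C_K R^A.
\end{equation}
\end{theorem}

\noindent \emph{Proof:} Let $\chi = \chi_M$, $h = \phi_{>M/D}$ and $l = \phi - h = P_{\leq M/D}\psi$. Split
$$g\phi^p = (1-\chi) g\phi^p + \chi g l^p + \chi g(\phi^p - l^p).$$

\noindent \textbf{The first term:} It is supported in $\F_M$, where
$$g|\phi|^p \lesssim g|\psi|^p + V^M |w| + F^M.$$
The middle piece goes into $F_1$ and the others into $F_2$. By $(\ref{layer})$,
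$$\| g\psi^p \|_{L^{6/5}(\F_M)} \lessapprox R^{-1/15} m^{-9/10} \leq R^{-1/15}(m^{-1/2} + m^{-A}),$$
which is acceptable for large $R$. The other two pieces are covered by $(\ref{pot})$.\vspace{3mm}

\noindent \textbf{The second term:} The function $l^p P_{\leq M/8}(\chi g)$ has degree at most $M/2$, so $P_{>M}$ annihilates it. By $(\ref{smooth})$ and Sobolev embedding, what remains has $L^{6/5}$ norm $O(M^{-A}(KR)^{p/2})$, which is at most $C_K m^{-A}$. It goes into $F_2$.\vspace{3mm}

\noindent \textbf{The third term:} Let $\phi^{(1)} = \phi 1_{\D} 1_{|u| \leq \lambda}$ and $\phi^{(2)} = \phi 1_{\D} 1_{|u| > \lambda}$. Put $a_i = |\phi^{(i)}| + \A_M' \phi^{(i)}$ for $i = 1,2$, and $a_3 = M^{-A}(KR)^{1/2}$. Where $\chi \neq 0$, $(\ref{ker1})$ and $(\ref{avg})$ give $|\phi| + |l| + |h| \lesssim a_1 + a_2 + a_3$. Considering which $a_i$ is largest,
$$|\phi^p - l^p| \lesssim a_1^{p-1}|h| + a_2^p + a_3^p.$$
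So by $(\ref{avg})$,
$$\chi g|\phi^p - l^p| \lesssim (V^M + \A_M V^M)|h| + F^M + \A_M F^M + C_K m^{-A}.$$
Together with $(\ref{pot})$, this proves $(\ref{dec})$.\vspace{3mm}

Since $g\phi^p \in L^{6/5}$, Lemma $\ref{l2.1}$ shows that all the norms below are finite. For $M = 1$ we have $g|\phi|^p \leq V^1 |\phi| + F^1$. So Lemma $\ref{l2.1}$ with $P$ the identity gives
$$\| \phi \|_{Y_1} \lesssim 1 + c^{2/3} \| \phi \|_{Y_1} + (KR/c)^A.$$
For small $c$ this proves $(\ref{L6})$, and also $(\ref{lts})$ for $M < D$.

For $M \geq D$ we have $w = P_{>N} h$, so $\| w \|_{X_M} \lesssim \| h \|_{X_M}$. Lemmas $\ref{l2.1}$ and $\ref{l2.2}$ and $(\ref{dec})$ then give
$$\| \phi_{>M} \|_{Y_M} \leq C m^{-1/2} + C_K m^{-A} + C c^{2/3} \| \phi_{>M/D} \|_{Y_{M/D}}.$$
Fix $c$ so that $C c^{2/3} D^A \leq \frac12$. Then $(\ref{lts})$ follows by induction on $M$. $\Box$

\section{Energy Increment}
We now show that the modified conformal energy, and its flux through light cones, obey bounds that do not depend on $K$.

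\begin{theorem}\label{t3.1}
If $(\ref{boot})$ holds and $\nu$, $R$ are large enough, then $\mathcal Z(T_1) \lesssim 1$.
\end{theorem}

\noindent \emph{Proof:} Let $M = N/D$, $h = \phi_{>M}$ and $l = \phi - h$, so that $\psi = l + Ih$. In this proof $\chi = \chi_N$, $\omega = N^{-9/10}$, $\A = \A_N$, $X = X_N$ and $\V = \V_N$. Take $\nu$ so large that $C_K \nu^{-A} \leq \nu^{-1/2}$. By $(\ref{lts})$ and $(\ref{ker1})$,
\begin{equation}\label{high}
\| h \|_X + \| w \|_X + \| w \|_{L^\infty L^2} + N^{-1} \| Ih_T \|_X \lesssim \nu^{-1/2}.
\end{equation}
This bounds the last term of $\mathcal Z$. For the other terms we use the equation
$$(\partial_T^2 + \Lambda^2)\psi + g\psi^p = G, \qquad G = g\psi^p - I(g\phi^p).$$
Suppose that
\begin{equation}\label{theta}
0 \leq \Theta \leq 1, \qquad |\nabla\Theta| \leq -\Theta_T, \qquad \Theta(T,\cdot) \text{ has degree at most } M.
\end{equation}
Multiply the equation by $\Theta\psi_T$ and integrate over $[0,T'] \times S^2$, where $T' \in J$. The jump of $g$ across $\partial\D$ has a favorable sign, so
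\begin{equation}\label{flux}
\aligned
\int \Theta \mathbf{e}(T') \, dy &+ \iint |\Theta_T| \Big( \frac{\zeta^2}{2} + \frac{g\psi^{p+1}}{p+1} \Big) + \iint \Theta |g_T| \frac{\psi^{p+1}}{p+1} \\
&\leq \E(0) + \iint \Theta \psi_T G,
\endaligned
\end{equation}
where $\mathbf{e}$ is the density of $\E$. The choice $\Theta = 1$ produces the first two terms of $\mathcal Z$.

To produce the third, fix $T_0$, $y_0$ and a sign. Let $\mathcal J$ be the square of the kernel of $P_{\leq M/4}$ centered at $y_0$, normalized to have integral one. It has degree at most $M$, and half of its mass lies within $C/N$ of $y_0$. Let $\vartheta$ decrease linearly from $1$ to $0$ on $|s - T_0| \leq (C+1)/N$, and be constant on either side. Put
$$\Theta(T,y) = \int \vartheta(T \pm d(y,y')) \mathcal J(y') \, dy'.$$
An operator that commutes with rotations does not raise the degree, so $(\ref{theta})$ holds. Also $|\Theta_T| \gtrsim N$ where $|T \pm d(y,y_0) - T_0| \leq 1/N$.

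By Lemma $\ref{l2.2}$ it therefore suffices to prove, for every $\Theta$ satisfying $(\ref{theta})$, that both
\begin{equation}\label{3.a}
\iint \Theta (Ih_T) G
\end{equation}
and
\begin{equation}\label{3.b}
\iint \Theta l_T G
\end{equation}
are $O(R)$. Let $Z = N^{-1}\A\zeta$. We first claim that
\begin{equation}\label{pots}
\| g\phi^{p-1} \|_{\V} + \| \chi g (\A\phi)^{p-1} \|_{\V} + \| g\psi^{p-1} \|_{\V} + \| gZ^{p-1} \|_{\V} \lesssim 1.
\end{equation}
For the first norm, use $(\ref{pot})$ at frequency $N$, where $\lambda \geq 1$ for large $\nu$. On the set $|u| > 1$ use $(\ref{conf})$ and Theorem $\ref{t1.2}$,
$$\iint_{|u| > 1} (g\phi^{p-1})^{3/2} \, dT dy \leq \iint_{|u| > 1} |u|^{3k+6} \, dt dx \lesssim 1.$$
The bound for the second norm then follows from $(\ref{avg})$. The third follows from the second, $|\psi| \lesssim \A\phi$, and $(\ref{layer})$. For the fourth, we have $Z^2 \lesssim \| \zeta(T) \|_{L^2}^2 \lesssim KR$, and $\Phi(Z^2) \lesssim KR/N^2$ by $(\ref{thin})$. Hence
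$$N^{-1} \Phi(g^{3/2} Z^{3k+6}) \lesssim N^{-3} R^{-3k/2} (KR)^{(3k+6)/2} = C_K \nu^{-3} \leq 1.$$
This proves $(\ref{pots})$.\vspace{5mm}

\noindent \textbf{The term $(\ref{3.a})$:} Theorem $\ref{t2.4}$ at frequency $N$ gives $G = g(\psi^p - \phi^p) + P_{>N}(F_1 + F_2)$. Also $g|\psi^p - \phi^p| \lesssim g(\psi^{p-1} + \phi^{p-1})|w|$. Move $P_{>N}$ onto $\Theta Ih_T$. By $(\ref{CS})$, $(\ref{dec})$, $(\ref{high})$ and $(\ref{pots})$,
$$|(\ref{3.a})| \lesssim \| Ih_T \|_X \big( \| h \|_X + \| w \|_X + \| F_2 \|_{L^{6/5}} \big) \lesssim N/\nu = R.$$

\noindent \textbf{The term $(\ref{3.b})$:} The function $\Theta l_T$ has degree at most $3M$, so $I$ fixes it, and
$$(\ref{3.b}) = \iint \Theta l_T \, g(\psi^p - \phi^p).$$
Split $g = \chi g + (1-\chi)g$.\vspace{3mm}

\noindent \emph{Case 1, the contribution of $\chi g$:} By Taylor's formula and $(\ref{ker1})$,
$$\phi^p - \psi^p = p \, l^{p-1} w + O\big( (|\phi| + \A\phi)^{p-2} (|h| + |w|)|w| \big).$$
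The function $\Theta l_T l^{p-1} P_{\leq N/8}(\chi g)$ has degree at most $N/2$, so it is orthogonal to $w$. By $(\ref{smooth})$, the linear term therefore contributes at most
$$C N^{-A} \| l \|_{L^\infty}^{p-1} \| l_T \|_{L^2} \| w \|_{L^2} \lessapprox N^{-A} R^{p/2} \leq 1.$$
For the quadratic term, $l_T = P_{\leq M}\psi_T$ and $|\psi_T| \leq \zeta + |\nabla\psi|$, so $|l_T| \lesssim N(Z + \A\phi)$. By $(\ref{CS})$, $(\ref{high})$ and $(\ref{pots})$, this term contributes at most
$$CN \iint \chi g (|\phi| + \A\phi + Z)^{p-1} (|h| + |w|)|w| \lesssim N/\nu = R.$$

\noindent \emph{Case 2, the contribution of $(1-\chi)g$:} This is supported in $\F_N$. We use
$$|\psi^p - \phi^p| \lesssim \psi^{p-1}|w| + |\phi|^p 1_{|\phi| \leq 2|w|}.$$
By $(\ref{layer})$ the first piece contributes
$$\| g\psi^{p-1} \|_{L^3(\F_N)} \| w \|_{L^6} \| l_T \|_{L^2} \lessapprox R^{4/3} \omega R^{1/2} \leq R^{14/15}.$$
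For the second piece, $g|\phi|^p = (\Omega/R)^{1/2} |u|^{p-6} \phi^6$ on $\D$. By $(\ref{conf})$ and Theorem $\ref{t1.2}$,
$$\iint_{\D} |u|^{p-6} \phi^6 1_{|\phi| \leq 2|w|} \, dT dy \lesssim \| w \|_{L^6}^6 + \iint_{|u| > 1} |u|^p \, dt dx \lesssim 1.$$
Since $\| l_T \|_{L^\infty} \lesssim N(KR)^{1/2}$ and $\Omega \lesssim \omega$ on $\F_N$, this piece contributes $O(K^{1/2} N \omega^{1/2}) = O(K^{1/2} N^{11/20})$. Both contributions are at most $R$ when $R$ is large. $\Box$

\section{Morawetz estimates}
In this section we return to $\R \times \R^2$, and constants depend only on $p$ and $E$. Put $\delta = \frac{1}{p+1}$ and $\Box = \partial_t^2 - \Delta$. Let $e$ be the density of $(\ref{1.2})$, let $j = -u_t \nabla u$, and let
\begin{equation}\label{ell}
\ell = u_t^2 - e = \frac14 \Box(u^2) + \Big( \frac12 - \delta \Big) u^{p+1}.
\end{equation}
The conservation laws
\begin{equation}\label{cons}
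e_t + \nabla \cdot j = 0, \qquad j_t + \nabla \cdot (\nabla u \otimes \nabla u) + \nabla\ell = 0
\end{equation}
hold in the sense of distributions, as does $(\ref{ell})$, because $u^p \in C(\R;L^2)$.

For $L \geq 1$ put $b_0 = L^{1-\delta}$, and define
$$Q(t,x_0) = \int \frac{\big( (x - x_0) \cdot j, \ (x - x_0) e \big)}{(|x - x_0|^2 + b_0^2)^{1/2}} \, dx \in \R \times \R^2.$$
Then $|Q| \lesssim 1$ and $|\nabla_{x_0} Q| \lesssim 1/b_0 \leq L^{-\delta}$. The next theorem says that this one bounded vector controls the Morawetz integral along every causal line.

\begin{theorem}\label{t4.1}
Suppose $t_2 - t_1 \geq L$, $|\beta| \leq 1$ and $x_2 = x_1 + \beta(t_2 - t_1)$. Then
\begin{equation}\label{mor}
\aligned
\mathcal G &:= \frac{1}{b_0} \int_{t_1}^{t_1 + b_0} \int_{|x - x_1| \leq 3b_0} |\nabla u + \beta u_t|^2 + u^{p+1} \, dx dt \\
&\lesssim |Q(t_2,x_2) - Q(t_1,x_1)| + L^{-\delta}.
\endaligned
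\end{equation}
\end{theorem}

\noindent \emph{Proof:} On $[t_1,t_2]$ define
$$s = \frac{(t - t_1)(t_2 - t)}{t_2 - t_1}, \qquad b = (L + s)^{1-\delta},$$
$$X = x - x_1 - \beta(t - t_1), \qquad a = (|X|^2 + b^2)^{1/2}.$$
Since $t_2 - t_1 \geq L$, we have $|b^{(i)}| \lesssim (L+s)^{1-\delta-i}$ for $i \leq 3$. Also $s \geq \frac12 \min(t - t_1, t_2 - t)$ and $(1-\delta)(1+4\delta) \geq 1 + \delta$. Therefore
\begin{equation}\label{err}
\int_{t_1}^{t_2} |b''| + \frac{b'^2}{b} + b^{-1-4\delta} \, dt \lesssim \int_{t_1}^{t_2} (L+s)^{-1-\delta} \, dt \lesssim L^{-\delta}.
\end{equation}

The Morawetz quantity is $M(t) = \int a_t e + \nabla a \cdot j \, dx$. Since $a_t = (bb' - \beta \cdot X)/a$,
\begin{equation}\label{ends}
M(t_i) = (1,-\beta) \cdot Q(t_i,x_i) + O(L^{-\delta}), \qquad i = 1,2.
\end{equation}
Let $\Pi$ be the orthogonal projection of $\R^3$ onto $(X,b)^\perp$. The Hessian of $a$ as a function of $(X,b)$ is $\Pi/a$. Put $\xi = \nabla u + \beta u_t$. By $(\ref{cons})$ and $e = u_t^2 - \ell$,
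\begin{equation}\label{dM}
M'(t) = \int \frac{|\Pi(-\xi, b'u_t)|^2}{a} + h\ell - \frac{b'^2}{a}\ell + \frac{bb''}{a} e \, dx,
\end{equation}
where
$$h = \frac{1 - |\beta|^2}{a} + \frac{b^2 + (\beta \cdot X - bb')^2}{a^3} \geq \frac{b^2}{a^3}.$$
Since $|\Pi(\xi,0)| \geq \frac{b}{a}|\xi|$, the first term in $(\ref{dM})$ is at least $\frac{b^2}{2a^3}|\xi|^2 - \frac{b'^2}{a} u_t^2$. We have $|\ell| \leq e$ and $a \geq b$. So by $(\ref{err})$, the terms with coefficients $b'^2/a$ and $bb''/a$ contribute $O(L^{-\delta})$ after integration in time.

In the term $h\ell$ we use $(\ref{ell})$. The function $h$ is homogeneous of degree $-1$ in $(X,b,bb')$, so
$$h \lesssim a^{-1}, \qquad |\nabla_{t,x} h| \lesssim a^{-2}, \qquad |\Box h| \lesssim a^{-2} b^{-1}.$$
H\"older's inequality gives $\int u^2 a^{-2} dx \lesssim b^{-4\delta} \| u \|_{L^{p+1}}^2$. Integrating by parts and using $(\ref{err})$,
$$\Big| \iint h \, \Box(u^2) \Big| = \Big| \Big[ \int 2huu_t - h_t u^2 \, dx \Big]_{t_1}^{t_2} + \iint u^2 \, \Box h \Big| \lesssim b_0^{-2\delta} + L^{-\delta} \lesssim L^{-\delta}.$$
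We conclude that
$$\int_{t_1}^{t_2} \int \frac{b^2}{a^3} (|\xi|^2 + u^{p+1}) \, dx dt \lesssim |M(t_2) - M(t_1)| + L^{-\delta}.$$
On the region of integration in $(\ref{mor})$ we have $a \sim b \sim b_0$. The theorem now follows from $(\ref{ends})$. $\Box$\vspace{5mm}

We measure concentration by
$$\sigma(t,x_0) = \min_{|\theta| = 1} \int_{|x - x_0| \leq 1} \frac12 |\theta \cdot \nabla u|^2 + \delta u^{p+1} \, dx, \qquad \sigma(t) = \sup_{x_0} \sigma(t,x_0) \leq E.$$

\begin{lemma}\label{l4.2}
Let $0 < \mu \leq 1$ and $L^{-\delta} = c_1 \mu^2$, with $c_1$ small. If $\sigma(t_1,x_1) \geq \mu$, $t_2 - t_1 \geq L$ and $|x_2 - x_1| \leq t_2 - t_1 + 2$, then
$$|Q(t_2,x_2) - Q(t_1,x_1)| \gtrsim \mu^2.$$
\end{lemma}

\noindent \emph{Proof:} Moving $x_2$ by at most $2$ changes $Q$ by $O(L^{-\delta})$. So we may assume $x_2 = x_1 + \beta(t_2 - t_1)$ with $|\beta| \leq 1$. With $\xi$ as above,
\begin{equation}\label{boost}
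e - \beta \cdot j = \frac12 |\xi|^2 + \frac12 (1 - |\beta|^2) u_t^2 + \delta u^{p+1} = \nabla u \cdot \xi + \ell + 2\delta u^{p+1}.
\end{equation}
Taking $\theta \perp \beta$ in the definition of $\sigma$, the first identity shows that
$$\int_{|x - x_1| \leq 1 + t - t_1} (e - \beta \cdot j)(t) \, dx \geq \mu$$
at $t = t_1$. The left side is nondecreasing in $t$. Indeed, by $(\ref{cons})$ its derivative is the integral over the boundary circle, with outer normal $n$, of
$$(u_t + \beta \cdot \nabla u)(u_t + n \cdot \nabla u) - (1 - \beta \cdot n)\ell.$$
This is the stress-energy tensor evaluated on the causal vectors $(1,\beta)$ and $(1,n)$, and so it is nonnegative.

Take a nonnegative cutoff, smooth at scale $b_0$ and supported in $(t_1,t_1+b_0) \times \{ |x - x_1| < 3b_0 \}$. Let it equal one when $t$ is in the middle third of this interval and $|x - x_1| \leq 2b_0$. Integrate the last expression in $(\ref{boost})$ against it, and divide by $b_0$. Apply Cauchy--Schwarz to $\nabla u \cdot \xi$. For $\ell$, use $(\ref{ell})$ and move $\Box$ onto the cutoff. This gives
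$$\mu \lesssim \mathcal G^{1/2} + \mathcal G + b_0^{-4\delta}.$$
Since $b_0^{-4\delta} \leq c_1\mu^2$, we get $\mathcal G \gtrsim \mu^2$ for small $c_1$. Now apply Theorem $\ref{t4.1}$. $\Box$\vspace{5mm}

\noindent \emph{Proof of Theorem $\ref{t1.2}$:} Let $\mu$ and $L$ be as in Lemma $\ref{l4.2}$. Consider finitely many points $(t_i,x_i)$ with $\sigma(t_i,x_i) \geq \mu$, whose times are at least $L$ apart. We claim that there are $O(\mu^{-7})$ of them.

Cover the range of $Q$ by $O(\mu^{-6})$ cubes whose side is a small multiple of $\mu^2$, and consider the points that $Q$ sends into one cube. By Lemma $\ref{l4.2}$, any two of them satisfy $|x_i - x_{i'}| > |t_i - t_{i'}| + 2$. So there is a bounded function $\tau(x)$ with $|\nabla\tau| \leq 1$ that equals $t_i$ on each disc $|x - x_i| \leq 1$. For $\gamma \in C_c^\infty(\R)$ with $\gamma \geq 0$ and $\int \gamma = 1$, $(\ref{cons})$ gives
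$$\iint \gamma(t - \tau(x)) (e - \nabla\tau \cdot j) \, dx dt = E.$$
The integrand is nonnegative, and $\nabla\tau = 0$ on the discs. As $\gamma$ tends to a point mass at the origin, each disc contributes at least $\mu$. So the cube contains at most $E/\mu$ points, and the claim follows.

Choosing a maximal $L$-separated subset of $\{ t : \sigma(t) > \mu \}$, we obtain
$$|\{ t : \sigma(t) > \mu \}| \lesssim \mu^{-7} L \lesssim \mu^{-(2p+9)},$$
and therefore
\begin{equation}\label{sig}
\int_{\R} \sigma(t)^{2p+10} \, dt \lesssim 1.
\end{equation}

Applying $(\ref{GN})$ after an area preserving linear change of variables gives, for every unit vector $\theta$,
$$\| f \|_{L^q}^q \lesssim_q \| f \|_{L^{p+1}}^{p+1} \big( \| \theta \cdot \nabla f \|_{L^2} \| \nabla f \|_{L^2} \big)^{(q-p-1)/2}.$$
Let $f$ be $u(t)$ multiplied by a cutoff that is supported in $|x - x_0| \leq 1$ and equals one for $|x - x_0| \leq \frac12$. Let $\theta$ be the minimizer in $\sigma(t,x_0)$. Then $\| \nabla f \|_{L^2} \lesssim 1$ and $\| \theta \cdot \nabla f \|_{L^2} \lesssim \sigma(t)^\delta$. Summing over $x_0 \in \frac12 \mathbf{Z}^2$,
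$$\| u(t) \|_{L^q}^q \lesssim_q \sigma(t)^{\delta(q-p-1)/2}.$$
The exponent is at least $2p + 10$ when $q \geq (p+1)(4p+21)$. So $(\ref{1.4})$ follows from $(\ref{sig})$. $\Box$

\section{Proof of Theorem $\ref{t1.1}$}

\begin{theorem}\label{t5.1}
If $(u_0,u_1) \in \HH$, then $u \in L^6_{t,x}(\R \times \R^2)$.
\end{theorem}

\noindent \emph{Proof:} By time reversal it suffices to consider $t \geq 0$. Lemma $\ref{l2.2}$ and Theorem $\ref{t3.1}$ provide a constant $C_0$, depending only on $p$ and $\| (u_0,u_1) \|_{\HH}$, with the following property. Given $K$, if $\nu$ and then $R$ are large enough, then for every $0 < \eta < 1/N$ we have $\mathcal Z(0) \leq C_0$, and $\mathcal Z(T_1) \leq K$ implies $\mathcal Z(T_1) \leq C_0$. Take $K = 2C_0$ and fix such $\nu$ and $R$.

For each $\eta$, the function $\psi$ is $C^1$ on $[0,\pi] \times S^2$, and $w \in L^6 \cap C([0,\pi];L^2)$. So $\mathcal Z$ is continuous. The set
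$$\{ T_1 \in [0,\pi] : \mathcal Z(T_1) \leq C_0 \}$$
is therefore nonempty, closed and open, and it contains $\pi$. By $(\ref{conf})$ and $(\ref{L6})$,
$$\iint_{t \geq 0, \ t + |x| < R\cot(\eta/2)} u^6 \, dx dt \leq (C_K R^A)^6.$$
The right side does not depend on $\eta$. Let $\eta \to 0$. $\Box$\vspace{5mm}

Theorems $\ref{t5.1}$ and $\ref{t1.2}$ give $u \in L^r_{t,x}$ for all $6 \leq r < \infty$. In particular $u^p \in L^{6/5}_{t,x}$. To obtain scattering we use the Strichartz estimate (see \cite{LS})
\begin{equation}\label{flat}
\| f \|_{L^6_{t,x}} + \| (f,f_t) \|_{L^\infty_t \dot\HH^{1/2}} \lesssim \| (f,f_t)(t_0) \|_{\dot\HH^{1/2}} + \| \Box f \|_{L^{6/5}_{t,x}}
\end{equation}
and the fractional Leibniz rule
$$\| |\nabla|^{1/2} (u^p) \|_{L^{6/5}_{t,x}} \lesssim \| u \|_{L^{3(p-1)/2}_{t,x}}^{p-1} \| |\nabla|^{1/2} u \|_{L^6_{t,x}}.$$
The last norm is finite on bounded time intervals, because $u^p \in C(\R;L^2)$. Divide $\R$ into finitely many intervals on which $\| u \|_{L^{3(p-1)/2}_{t,x}}$ is small, and apply $(\ref{flat})$ to $|\nabla|^{1/2} u$ on each of them. This shows that $|\nabla|^{1/2} u \in L^6_{t,x}$ and $|\nabla|^{1/2}(u^p) \in L^{6/5}_{t,x}$ globally.

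Let $S(t)$ be the free wave group. By $(\ref{flat})$, $S(-t)(u,u_t)(t)$ is Cauchy in both $\dot\HH^{1/2}$ and $\dot\HH^1$ as $t \to \pm\infty$. This proves $(\ref{1.3})$. $\Box$

\end{document}
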